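\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\kk}{{\bf k}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Int}{\operatorname{int}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Algebraicity in wall-crossing formulas of complex integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

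\begin{document}
\maketitle

\begin{abstract}
We prove that the generating series of Donaldson-Thomas invariants of a polarized complex integrable system with central charge are algebraic functions, for all rational rays and sectors. We deduce the conjecture of Kontsevich and Soibelman that the corresponding stability data are analytic and satisfy uniform exponential bounds. The system is assumed to be nodal in codimension one and to satisfy a growth condition at infinity. Its singularities in higher codimension are arbitrary. The results apply to Hitchin systems of every rank.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Wall-crossing structures of integrable systems}

Over the smooth part $B^0$ of its base, a complex integrable system with central charge has a local system of lattices $\Gamma$ and periods $Z_\gamma$, $\gamma\in\Gamma$. Kontsevich and Soibelman proposed that these data determine Donaldson-Thomas invariants $\Omega_b(\gamma)$, $b\in B^0$, which satisfy the wall-crossing formulas (see [KoSo1], Section 2.7, and [KoSo3]). In physics these numbers count BPS states of a four-dimensional $\mathcal N=2$ theory. Their generating series are formal automorphisms $A_V$ of a torus, one for each strict sector $V\subset\C$.

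The notion of analytic stability data was introduced in [KoSo4]. Section 3.9 of that paper conjectures that {\it polarized} integrable systems give analytic stability data with uniform exponential bounds, in contrast with compact Calabi-Yau $3$-folds. Section 6.3 announces a much smaller class of stability data, for which the series $A_V$ are algebraic. Integrable systems should belong to it, since their mirror duals are predicted in [KoSo3] to be algebraic varieties.

In this paper we prove both the algebraicity of the series and the bounds. Our main result, Theorem \ref{main}, says the following.

\medskip
{\it Consider a polarized integrable system with central charge which is nodal in codimension one and satisfies the growth condition (III) below. Then at every point of $B^0$ the automorphism $A_V$ is given by algebraic functions whenever the boundary rays of $V$ are rational. The stability data are analytic everywhere, and $|\Omega_b(\gamma)|\le R^{|\gamma|}$ for generic $b$, with $R$ locally uniform on $B^0$.}
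\medskip

Algebraicity has been approached through explicit functional equations, for quivers ([Re], [Ma]) and for particular spectral networks ([GaLoMaMoNe], [Ma]). Appendix F of [GaLoMaMoNe] gives a heuristic argument for all theories of class S, assuming a finiteness property of the networks. For cluster scattering diagrams the question is discussed in [BuLeMoMuRe], Section 9.3. In these approaches one starts from a finite object, such as a quiver or a chamber with finite spectrum. A general integrable system provides no such object. For example, for the Hitchin system of a compact curve one expects the active rays to be dense.

The construction of $\Omega_b(\gamma)$ in [KoSo3] by attractor trees depends on finiteness assumptions. Unconditional constructions are available for quadratic differentials ([BrSm], [Ha], [HoMo]) and for some cubic differentials ([KiTa]). We therefore include a construction which works in our generality. It produces a non-archimedean mirror in the sense of [KoSo2], and our main task is to find functions on that mirror.

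The reconstruction theorems of [KoSo2], [GroSi] and [Gr] require local models or local hypotheses at all singular points. We use only the fact that the non-nodal points have real codimension at least four. We cut them out by convex polyhedra which overlap very little, and prove a vanishing theorem on the complement by a piecewise linear version of the bumping method of [AnGr]. This gives many functions, and Siegel's counting argument bounds their transcendence degree. Algebraicity then follows from the rigidity of a family of rational curves. The idea of reading $A_V$ from such families comes from [KoSo4], Section 3.

\subsection{Contents of the paper}

In Section \ref{setup} we state the assumptions and the main theorem, and prove that the wall-crossing structure is determined by its behavior at the nodal points. Section \ref{models} describes local models of the mirror. The key technical result is Theorem \ref{vanishing} in Section \ref{cohomology}. We use it there to construct the mirror and the wall-crossing structure.

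In Section \ref{functions} we construct functions on the mirror, continue them around the circle of phases, and prove the algebraicity and the exponential bounds. Section \ref{final} contains examples. In the Appendix we prove the Hodge-theoretic statement which provides convex neighborhoods of arbitrary singular points.

\section{Integrable systems and stability data}\label{setup}

\subsection{The base of an integrable system}

Let $B$ be a connected Stein manifold of dimension $n$, let $D\subset B$ be an analytic hypersurface, and put $B^0=B-D$. Let $\Gamma$ be a local system of lattices of rank $2n$ on $B^0$ with a non-degenerate integer skew-symmetric form $\la\bullet,\bullet\ra$. Let $Z$ be a holomorphic section of $\Gamma_\C$, and put $Z_\gamma=\la\gamma,Z\ra$. In the geometric situation $\Gamma$ is the first homology of the fibers, and $dZ_\gamma$ is the integral of the symplectic form over $\gamma$. We will not need the total space.

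\begin{defn}\label{system}
We call these data a polarized integrable system if the following conditions hold.

(I) Polarization. The image of $dZ$ is isotropic, and $g(v,v)=\frac i2\la dZ(v),\overline{dZ(v)}\ra$ is positive definite. Thus $g$ is a K\"ahler metric with potential $K=\frac i2\la Z,\overline Z\ra$.

(II) Nodal degeneration. There is a closed analytic subset $\Sigma\subset D$, of codimension at least $2$ in $B$, with the following property. Near each $p\in D-\Sigma$ there are a single-valued section $\gamma_0$ of $\Gamma$ and an integer $k>0$ such that $z=Z_{\gamma_0}$ is a local coordinate defining $D$, and all the functions
$$Z_\gamma-k\la\gamma_0,\gamma\ra\frac{z\log z}{2\pi i}$$
are holomorphic. Moreover, the smooth Hermitian form $g+\frac k{2\pi}\log|z|\,|dz|^2$ is positive definite on $T_pD$. Equivalently, for real $\gamma\in\gamma_0^\perp$ the form $dZ_\gamma$ vanishes on $T_pD$ only if $\gamma\in\R\gamma_0$.

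(III) Growth. The closed form $\la Z,dZ\ra$ is equal to $du$ for a holomorphic function $u$. We have $K\to+\infty$ at infinity of $B$, and $|u|\le\varkappa K+C$ for some constants $0\le\varkappa<1$ and $C$.
\end{defn}

We put $B'=B-\Sigma$. For $\theta\in\R$ write $e^{-i\theta}Z=y+ix$ with $y,x\in\Gamma_\R$, and put $y_\gamma=\la\gamma,y\ra$, $x_\gamma=\la\gamma,x\ra$. We usually omit $\theta$ from the notation. Define the potential $H_\theta=\frac12(K-\Im(e^{-2i\theta}u))$, cf. [KoSo3]. Then
\begin{equation}\label{basic}
g=\la dy,dx\ra,\quad K=\la y,x\ra=H_\theta+H_{\theta+\pi/2},\quad dH_\theta=\la dy,x\ra,\quad dH_{\theta+\pi/2}=\la y,dx\ra.
\end{equation}
Hence $y$ is a local diffeomorphism $B^0\to\Gamma_\R$. It defines an affine structure, in which the Hessian of $H_\theta$ is $g$.

The following result is all that we need to know about $\Sigma$. It is proved in the Appendix.

\begin{prp}\label{potentials}
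a) The function $u$ extends holomorphically to $B$, and $K$ extends to a continuous strictly plurisubharmonic function. If $f$ is holomorphic on an open subset of $B$, then $|df|_g$ is locally bounded on that subset.

b) Every $p\in B$ has a neighborhood $N$ and a flat section $Z(p)$ of $\Gamma_\C$ over $N-D$ with the following properties. For every flat section $\xi$ over $N-D$ the function $Z_\xi$ is holomorphic on $N$, with value $\la\xi,Z(p)\ra$ at $p$. Write $e^{-i\theta}Z(p)=y(p)+ix(p)$, and put
$$\ell_p=\la y,x(p)\ra-H_{\theta+\pi/2}(p),\qquad h_p=H_\theta-\ell_p.$$
Then $h_p(p)=0$, and $h_p>0$ on $N-\{p\}$, for all $\theta$.
\end{prp}

By (III) the functions $H_\theta$ tend to $+\infty$ uniformly in $\theta$. We put $c_*=1-\inf_{b,\theta}H_\theta(b)$. If $H_\theta(b)>c_*$ then $K(b)>1$.

\subsection{Reminder on stability data, and the main theorem}

We use the algebra with basis $e_\gamma$, $\gamma\in\Gamma$, in which
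$$e_\gamma e_\eta=(-1)^{\la\gamma,\eta\ra}e_{\gamma+\eta},\qquad \{e_\gamma,e_\eta\}=\la\gamma,\eta\ra e_\gamma e_\eta.$$
After a change of signs it is the algebra of Laurent polynomials over $\Q$. The derivations $\{e_\gamma,\bullet\}$ span a graded Lie subalgebra $\g\subset Vect_\Gamma$.

Stability data on $\g$ consist of a central charge $Z$ and numbers $a(\gamma)\in\Q$, $\gamma\neq0$. They must satisfy the Support Property: $|\gamma|\le C|Z_\gamma|$ whenever $a(\gamma)\ne0$. One writes $a(\gamma)=-\sum_{j|\gamma}\Omega(\gamma/j)/j^2$. To a ray $l$ one assigns the automorphism $A_l=\exp\sum_{Z_\gamma\in l}a(\gamma)\{e_\gamma,\bullet\}$, and to a strict sector $V$ the clockwise product $A_V$ of the $A_l$, $l\subset V$. A single charge with $\Omega(\gamma)=1$ gives $T_\gamma:e_\eta\mapsto(1-e_\gamma)^{\la\gamma,\eta\ra}e_\eta$.

A {\it wall-crossing structure} on $B^0$ is a family $\sigma_b$ of stability data with central charges $Z(b)$ which is continuous in the sense of [KoSo1], Section 2.3. This means that the Support Property is locally uniform and the wall-crossing formulas hold.

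\begin{defn}
A wall-crossing structure is standard if every $p\in D-\Sigma$ has a neighborhood and a number $\ep>0$ with the following property. If $b$ is in this neighborhood and $|Z_\gamma(b)|<\ep$, then $\Omega_b(\gamma)=k$ for $\gamma=\pm\gamma_0$, and $\Omega_b(\gamma)=0$ otherwise.
\end{defn}

This expresses the initial condition of [KoSo1,3]: the only light charges near a nodal fiber are its vanishing cycles.

We call the ray $\R_{>0}e^{i\theta}$ {\it rational} if the numbers $\Im(e^{-i\theta}Z_\gamma)$, $\gamma\in\Gamma$, form a cyclic group. For fixed $\theta$ this holds on a dense subset of $B^0$, because $x$ is a local diffeomorphism. For a rational central charge it holds for all rays of rational slope. We call $b$ {\it generic} if $Z(b)$ maps no sublattice of rank two into a line.

\begin{thm}\label{main}
A polarized integrable system has exactly one standard wall-crossing structure $(\sigma_b)$. It has the following properties.

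a) Algebraicity. Let $b\in B^0$, and let $\sigma$ be either $\sigma_b$ or any stability data sufficiently close to it. Let $V$ be a rational ray, or a strict sector with rational boundary rays. Then all the series $A_V^\sigma(e_\eta)$ are algebraic over the field of rational functions on the torus.

b) Analyticity. All $\sigma_b$ are analytic. Locally on $B^0$ there is a constant $R$ such that, for all sectors $V$ of angle at most $\pi/2$ and all $\eta$ in a basis of $\Gamma$, the coefficient of $e_\gamma$ in $A_V(e_\eta)/e_\eta$ has modulus at most $R^{|\gamma|}$. Moreover $|\Omega_b(\gamma)|\le R^{|\gamma|}$ for generic $b$.
\end{thm}

\subsection{Uniqueness}

The wall-crossing formulas are triangular with respect to the mass $|Z_\gamma|$. We use this in the following form.

\medskip
(T) {\it Suppose that two wall-crossing structures have $a_b(\eta)=a'_b(\eta)$ for all $\eta$ with $Z_\eta(b)\in(0,1)\cdot Z_\gamma(b)$. Then $a(\gamma)-a'(\gamma)$ is constant near $b$.}

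\begin{prp}\label{unique}
Any two standard wall-crossing structures coincide.
\end{prp}

{\it Proof.} Let $\Delta\subset B^0\times\C^*$ be the set of $(b,t)$ such that $a_b(\gamma)\ne a'_b(\gamma)$ for some $\gamma$ with $Z_\gamma(b)\in(0,1]\cdot t$. By (T) and the Support Property, $\Delta$ is closed. If $(b,t)\in\Delta$ and $|t|$ is minimal on its ray, then $t=Z_\gamma(b)$ for some $\gamma$, and $\Delta$ contains the graph of $Z_\gamma$ near $b$.

Suppose that $(b_1,t_1)\in\Delta$. Let $m(b)$ be the least $|t|$ with $(b,t)\in\Delta$. The function $-\log m$ is upper semicontinuous, and wherever it is finite it is touched from below by a pluriharmonic function. So it is plurisubharmonic. It is bounded above near $D-\Sigma$, because both structures are standard. Hence it extends to $B'$, and then across the codimension two set $\Sigma$ (see [GrRe]). Thus $m$ has a positive lower bound over every compact subset of $B$.

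Fix $c>|t_1|+\max_\theta H_\theta(b_1)$. Choose a holomorphic function $f$ on $B$ which vanishes on $D$ but not at $b_1$, with $|f|<1/e$ on the compact set $\{\min_\theta H_\theta\le c\}$. Let $m\ge m_0>0$ on this set. Put $\beta=\log(-\log|f|)$. For small $\delta>0$ the function $|t|+H_{\arg t+\pi/2}(b)+\delta\beta(b)$ attains a minimum, which is less than $c$, on the part of $\Delta$ over this set. Hence for some $\gamma$ the function
$$\Psi+\delta\beta,\qquad \Psi=|Z_\gamma|+H_{\arg Z_\gamma+\pi/2},$$
has a local minimum at a point $b\in B^0$.

Take $\theta=\arg Z_\gamma(b)$. Let $v$ be the gradient of $y_\gamma$ at $b$, and let $q=|v|_g$. By (\ref{basic}) we have $dx(v)=-\gamma$. Hence $dx_\gamma(v)=0$ and $d\Psi(v)=q^2+|Z_\gamma|$. Since $b$ is critical, $\delta^2|d\beta|_g^2\ge q^2+2m_0$.

The Laplacian of $\beta$ is $-|d\beta|_g^2$, since $\log|f|$ is harmonic. The Laplacian of $K$ is constant, $u$ and $\arg Z_\gamma$ are harmonic, and $|u|$, $|du|_g$ are bounded. So the Laplacian of $\Psi$ at $b$ is at most $C(1+q^2)$, with $C$ independent of $\gamma$ and $\delta$. We obtain $0\le C(1+q^2)-(q^2+2m_0)/\delta$. This is false for small $\delta$. $\blacksquare$

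\subsection{Stability data as torsors on the circle}\label{circle}

Let $\TT$ be the sheaf on $\Gamma_\R$ whose stalk at $y$ consists of the series $f=\sum c_\gamma e_\gamma$, $c_\gamma\in\Q$, such that $y_\gamma\ge\ep|\gamma|-C$ on the support of $f$, for some $\ep,C>0$. The function $\val f=\min\{y_\gamma\,|\,c_\gamma\ne0\}$ is continuous. We keep the notation $\TT$ for pull-backs of this sheaf.

For a continuous function $\tau$ let $I_\tau$ be the subsheaf defined by $\val f>\tau$. For a constant $\lambda\ge0$ put $\GG_\lambda=\exp\{I_\lambda,\bullet\}$, and put $\GG=\GG_0$. If $0<\lambda<\lambda'\le2\lambda$ then $\GG_\lambda/\GG_{\lambda'}\simeq I_\lambda/I_{\lambda'}$. Local sections of a $\GG$-torsor will be called {\it frames}.

Given a central charge $Z$, pull back $\GG$ to the circle by $\theta\mapsto\Re(e^{-i\theta}Z)$. The stalk at $\theta$ is the group attached in [KoSo4] to the open half-plane with bisector $e^{i\theta}$. So a representative for a cyclic cover by half-planes is a \v Cech cocycle. In this language [KoSo4], Sections 2.3 and 2.5, says the following.

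\medskip
{\it Stability data with central charge $Z$ correspond bijectively to isomorphism classes of $\GG$-torsors on the circle. Nearby stability data are obtained by moving $Z$ and keeping the cocycle.}
\medskip

The torsor of given stability data has canonical frames $s(\theta)$, defined on $(\theta-\pi/2,\theta+\pi/2)$. They satisfy $s(\theta')=A_{[\theta,\theta')}s(\theta)$ for $0\le\theta'-\theta<\pi$.

\begin{lmm}\label{truncation}
Let $\sigma,\sigma'$ have the same central charge. If their torsors are isomorphic modulo $\GG_\ep$, then $a(\gamma)=a'(\gamma)$ whenever $|Z_\gamma|<\ep$.
\end{lmm}

{\it Proof.} Let $m$ be the minimum of $\ep$ and of those $|Z_\gamma|$ for which $a(\gamma)\neq a'(\gamma)$. In the frames $s(\theta),s'(\theta)$ the isomorphism is a germ $h(\theta)$ of $\GG/\GG_\ep$ at $\theta$. For $\theta'$ near $\theta$ we have $h(\theta')=A'h(\theta)A^{-1}$, where $A,A'$ are the changes of the two frames. For any $m'<m$ we have $A\equiv A'$ modulo $\GG_{m'}$ if $\theta'$ is close enough to $\theta$.

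Conjugation preserves valuations. Hence $\nu(\theta)=\min(m,\val\log h(\theta))$ is lower semicontinuous. Near a point where $\nu<m$ it is a minimum of finitely many positive functions $\Re(e^{-i\theta'}Z_\gamma)$, so it is strictly concave. The minimum of $\nu$ cannot be attained at such a point. Thus $\nu\equiv m$.

If $m<\ep$, take $\gamma$ with $|Z_\gamma|=m$ and $a(\gamma)\ne a'(\gamma)$. The coefficient of $e_\gamma$ in $\log h$ jumps by $a'(\gamma)-a(\gamma)$ at $\theta=\arg Z_\gamma$. So it is non-zero on one side of this point, where $y_\gamma<m$. This is a contradiction. $\blacksquare$

\section{Local models of the mirror}\label{models}

\subsection{Charts and convexity}

Fix $\theta$ and write $H=H_\theta$. Near a point of $B^0$ we call $y$ a {\it chart}. Near $p\in D-\Sigma$ we will use two charts.

Put $\zeta=e^{-i\theta}z$. We call the functions $y_\gamma$, $\gamma\in\gamma_0^\perp$, {\it invariant}. By (II), a basis of them together with $\Im\zeta$ is a smooth coordinate system on a small box $U$ around $p$. The common level curves of the invariant functions will be called {\it lines}. In the affine structure they are parallel to $\gamma_0$. Let
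$$S^\pm=\{\Re\zeta=0,\ \pm\Im\zeta>0\},\qquad U^\pm=U-(D\cup S^\mp).$$
Trivialize $\Gamma$ on $U^+$ and on $U^-$ so that the trivializations agree on $\{\Re\zeta>0\}$. We get two maps $y^\pm$. In either trivialization
$$y_\gamma=\frac{k\la\gamma_0,\gamma\ra}{2\pi}\big(\Im\zeta\,\log|z|+\Re\zeta\,\arg z\big)+\text{a smooth function}.$$
Hence $y^\pm$ extend continuously to $U$, and
\begin{equation}\label{shear}
y^-=y^++k\min(0,\Re\zeta)\,\gamma_0.
\end{equation}
If $\la\gamma_0,\gamma\ra>0$, then $y^\pm_\gamma$ is a strictly decreasing function of $\Im\zeta$ along each line. So $y^\pm$ are homeomorphisms of $U$ onto open subsets of $\Gamma_\R$. These are the charts near $p$.

We call a smooth function {\it tame} if near each point of $D-\Sigma$ it is a smooth function of the invariant coordinates.

\begin{lmm}\label{convex}
Let $\chi$ be tame. On a given compact subset of $B'$, and for all small $\ep$, the function $H+\ep\chi$ is convex and Lipschitz in every chart.
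\end{lmm}

{\it Proof.} The differentials of the invariant functions have bounded $g$-norm, by Proposition \ref{potentials} a). So the Hessian of $\chi$ is bounded by a multiple of $g$, and $H+\ep\chi$ is convex on $B^0$.

Near $S^-$ the affine coordinate is $y^-$. The derivative of our function in the direction $\gamma_0$ is $\Im\zeta+\ep\partial_{\gamma_0}\chi$. It is negative on $S^-$, since $\partial_{\gamma_0}\chi=0$ near $D$. By (\ref{shear}), the function has a convex bend along $S^-$ in the chart $y^+$. The other chart is treated in the same way. Generic segments avoid $D$, so convexity follows by continuity. The Lipschitz bound holds because $x$ is bounded on $U^\pm$. $\blacksquare$

A {\it ball} centered at $p\in B'$ is a neighborhood $\{h_p<w\}$ of $p$ with $w$ small. If $p\in B^0$ we require that its closure does not meet $D$. Balls are convex in every chart. If $p\in D$, then on each line in $\{\Re\zeta=0\}$ the function $h_p$ is minimal at $D$. So together with any point of $S^\pm$ the ball contains the segment of the line which joins this point to $D$.

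\subsection{The nodal model}

Over $B^0$ our local model is the sheaf $\OO=\TT$. Near $p\in D-\Sigma$ we use the focus-focus model of [KoSo2]. Take the sheaves $\TT$ on $U^+$ and $U^-$, with monomials $e^+_\gamma$ and $e_\gamma^-$, and glue them by
\begin{equation}\label{mutation}
e_\gamma^+=(1-e_{\gamma_0})^{k\la\gamma_0,\gamma\ra}e^-_\gamma.
\end{equation}
This is $T_{\gamma_0}^k$ on $\{\Re\zeta>0\}$. Taking the monodromy into account, it is $T_{-\gamma_0}^{-k}$ on $\{\Re\zeta<0\}$. So the model is defined for all $\theta$ at once. Over $\{b\}\times S^1$ its frames form the torsor of the stability data whose only non-zero invariants are $\Omega(\pm\gamma_0)=k$.

Put $\vartheta_\gamma=e_\gamma^+$, $v_\gamma=y^+_\gamma$ if $\la\gamma_0,\gamma\ra\ge0$, and $\vartheta_\gamma=e^-_\gamma$, $v_\gamma=y^-_\gamma$ otherwise. The $\vartheta_\gamma$ form a basis of the Poisson algebra of functions which are Laurent polynomials in both $e^+$ and $e^-$. Let $\Theta$ be the sheaf on $U$ of series $\sum c_\gamma\vartheta_\gamma$ such that, locally, $v_\gamma\ge\ep|\gamma|-C$ on the support. In both charts the valuation of such a series is $\min v_\gamma$. On $U-D$ the sheaf $\Theta$ is a subsheaf of the glued sheaf. We define $\OO$ to be the glued sheaf, extended to $D$ by the stalks of $\Theta$.

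The sheaves $I_\tau$ and $\GG_\lambda$ are defined for $\OO$ as before. For balls in $B^0$ we put $\vartheta_\gamma=e_\gamma$ and $v_\gamma=y_\gamma$. For a locally closed set $E$ we denote by $\Q_E$ the constant sheaf on $E$ extended by zero.

\begin{lmm}\label{pieces}
Let $\tau\le\tau'$ be continuous functions on a ball. The sheaf $I_\tau/I_{\tau'}$ contains $\bigoplus_\gamma\Q_{\{\tau<v_\gamma\le\tau'\}}$. The quotient is a direct sum of sheaves
\begin{equation}\label{half}
\Q_{S\cap\{\tau<v_\gamma\le\tau'\}},\qquad\la\gamma_0,\gamma\ra\ne0,
\end{equation}
where $S$ is that one of $S^\pm$ on which $v_\gamma$ increases along the lines away from $D$.
\end{lmm}

{\it Proof.} The subsheaf comes from $\Theta$, which coincides with $\OO$ outside $S^+\cup S^-$. Everything is graded by $\Gamma/\Z\gamma_0$. Take the class of $\gamma$, with $m=k\la\gamma_0,\gamma\ra>0$. In this class $\Theta$ differs from $\OO$ only on $S^-$. There all monomials of the class have valuation $v_\gamma$, and by (\ref{mutation}) the quotient is $\Q[e_{\gamma_0}^{\pm1}]/(1-e_{\gamma_0})^m$. The case $m<0$ is symmetric, and for $m=0$ there is no quotient. $\blacksquare$

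The compactly supported cohomology of a half-open interval vanishes. Projecting along the lines, we see that a locally closed set has $H^*_c=0$ if its intersection with every line is a half-open interval or empty. This will dispose of the sheaves (\ref{half}).

\begin{cor}\label{local}
a) For a closed ball $N$ and constants $\lambda<\lambda'$ we have $H^1(N,I_\lambda/I_{\lambda'})=0$.

b) Let $W$ be the intersection of a ball with finitely many sets $\{\la y,\xi\ra<c\}$, where $\xi$ is flat and single-valued. Then every section of $\varprojlim_\lambda\OO/I_\lambda$ over $W$ is a series $\sum c_\gamma\vartheta_\gamma$ convergent on $W$. In particular $\OO=\varprojlim\OO/I_\lambda$ and $\GG=\varprojlim\GG/\GG_\lambda$.
\end{cor}

{\it Proof.} a) The sheaf $\Q_{\{\lambda<v_\gamma\le\lambda'\}}$ gives the relative cohomology of two compact convex sets. The sets in (\ref{half}) meet the lines of $N$ in half-open intervals.

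b) The sheaves (\ref{half}), with $\tau=-\infty$ and $\tau'=\lambda$, have no sections over $W$. Indeed, a section is constant along a segment of a line ending at $D\cap W$, where the stalk is zero. The coefficients $c_\gamma$ are constant because $W\cap\{v_\gamma\le\lambda\}$ is convex. $\blacksquare$

\subsection{Mirrors}\label{mirrors}

\begin{defn}
A mirror over an open subset of $B'\times S^1$, or of $B'\times\{\theta\}$, is a sheaf $\OO$ of Poisson algebras with a maximal atlas of local isomorphisms with the above models, whose transition maps belong to $\GG$.
\end{defn}

The nodal model is compatible with $\TT$ outside $D$. Hence mirrors form a gerbe: they exist locally, and any two are locally isomorphic. Over $B^0$ a mirror is the same as a $\GG$-torsor.

Dividing the isomorphisms by $\GG_\lambda$ we get the gerbe of {\it mirrors modulo $\lambda$}. A mirror modulo $\lambda$ determines sheaves $I_\tau/I_{\tau'}$ for all $\tau\le\tau'\le\tau+\lambda$, since $\GG_\lambda$ acts trivially on these quotients. We use the usual obstruction theory (see [Gi]). The obstructions to lifting an object and an isomorphism from $\lambda$ to $2\lambda$ lie in $H^2(I_\lambda/I_{2\lambda})$ and $H^1(I_\lambda/I_{2\lambda})$ respectively. Two lifts of an isomorphism differ by an element of $H^0(I_\lambda/I_{2\lambda})$.

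The valuation is continuous, so a section of $\GG$ over a compact set belongs to some $\GG_\ep$, $\ep>0$. Apply this to the discrepancies between finitely many local choices. We see that {\it over a compact set, for small $\ep$, there is a mirror modulo $\ep$, and any two given mirrors are isomorphic modulo $\ep$}.

\section{The vanishing theorem}\label{cohomology}

\subsection{Admissible sets}

Fix $\theta$. A {\it half-space} near a point of $B$ is a set $\{\la y,\xi\ra>c\}$, where $\xi$ is a flat single-valued section of $\Gamma_\R$ outside $D$.

\begin{defn}\label{admissible}
A compact set $Y\subset B'$ is $m$-polyhedral if $Y=P-(U_1\cup\dots\cup U_r)$, where:

1) $P\subset B$ is compact. Near each $b\in P$ it is given by finitely many inequalities $\la y,\xi_j\ra\le c_j$ with $c_j>0$, which are equalities at $b$. We call them the facets through $b$.

2) Each obstacle $U_i$ is open. Near each point of $P\cap\overline U_i$ it is a finite intersection of half-spaces.

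3) If $b\in P$ lies in some $\overline U_i$, then the number of closures $\overline U_j$ containing $b$, plus the number of facets through $b$, is at most $m$.

We call $Y$ admissible if it is $(2n-3)$-polyhedral and satisfies one more condition:

4) For any $2n-1$ facets through a point of $Y$, the real span of the $\xi_j$ meets $\Gamma$ in a lattice of rank at most $2n-2$.
\end{defn}

We construct such sets from power diagrams of the functions $h_p$. A {\it net} for a compact set $M\subset B$ consists of finitely many points $p_j$, small neighborhoods $N_j$ of them, and numbers $0<w_j<1$. We require that $N_j\cap\Sigma=\emptyset$ if $p_j\notin\Sigma$. We also require, for all $\theta$, that $h_{p_j}>w_j$ on $\partial N_j$ and that the subsets $\{h_{p_j}<w_j\}\subset N_j$ cover $M$. By Proposition \ref{potentials} there are nets with arbitrarily small $N_j$ and $w_j$, and the $w_j$ can be perturbed.

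Put $\ell_j=\ell_{p_j}+w_j$ on $N_j$ and $\ell_j=-\infty$ outside. Then
\begin{equation}\label{net}
H<\max_j\ell_j\le H+\max_jw_j\ \text{ on }M,\qquad\ell_j<H\ \text{ near }\partial N_j.
\end{equation}

\begin{prp}\label{sets}
Let $c>c_*$, and let $M_0\subset B'\cap\{H_{\theta_0}<c\}$ be compact. There is a compact set $M_1\subset B'$ such that for every $\theta$ near $\theta_0$ there is an admissible set $Y$ with
$$M_0\subset\Int Y,\qquad Y\subset M_1\cap\{H_\theta<c\}.$$
\end{prp}

{\it Proof.} {\bf Step 1.} Take a fine net for a compact neighborhood of $\{H\le c\}$, and put
\begin{equation}\label{polytope}
P=\{H\le c,\ \ell_j\le c\ \text{ for all }j\}.
\end{equation}
By (\ref{net}) we have $M_0\subset\Int P$ and $P\subset\{H<c\}$. Condition 1) holds with $\xi_j=x(p_j)$ and $c_j=c-w_j+H_{\theta+\pi/2}(p_j)>0$. Stratify $B$ by complex manifolds, compatibly with $D$ and $\Sigma$. By Sard's theorem we can choose the $w_j$ so that the equations $\ell_j=c$ are mutually transversal on all strata.

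{\bf Step 2.} Put $m=2n-3$, so that $\dim_\R\Sigma<m$. (For $n=1$ there are no obstacles.) Take a second fine net, with points $p_i'$ and functions $\ell'_i$. For each $i$ with $p'_i\in\Sigma$ consider the following list of functions on $N_i'$:
$$\ell'_i-\ell'_j\quad(j\ne i),\qquad c-\ell_j\quad(\text{all }j).$$
For generic $w'_j$, fewer than $m$ of them vanish at any point of $\Sigma$. They are all non-negative on the compact subset of $\Sigma\cap P$ where $\ell'_i=\max_j\ell'_j$. Hence for small $\eta>0$ the sum of any $m$ of them is greater than $\eta$ on that subset.

Choose $0<\ep<\eta/m$. Let $U_i$ be the set of points of $N_i'$ near $P$ at which all $\ell_i'-\ell_j'>-\ep$ and all such sums are greater than $\eta$. These sets cover $\Sigma\cap P$, and their closures avoid $M_0$. By (\ref{net}), for small $\eta$ we have $\overline U_i\subset N_i'$. For the same reason, on $P\cap\overline U_i$ an inequality is strict near the boundary of the domain of any function occurring in it. So 2) holds.

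Let $b\in P\cap\overline U_i$. Each other closure $\overline U_j$ containing $b$, and each facet through $b$, gives a function in the list which is at most $\ep$ at $b$. There are fewer than $m$ of these, since $m\ep<\eta$. This proves 3).

The same nets and constants work for $\theta$ near $\theta_0$, and the resulting sets lie in one compact subset $M_1\subset B'$. The transversality in Step 1 can be restored for each $\theta$ by an arbitrarily small change of the $w_j$.

{\bf Step 3.} Consider the set of points of $P$ which lie on given facets $j\in J$, where $|J|=2n-1$. By transversality it avoids $D$ and is a finite union of affine segments. There are no circles, since $H$ is strictly convex. By 3) the segments avoid all $\overline U_i$.

Near each segment $\Gamma$ is trivial, and we add the inequality
$$\Big\la y,\ \xi'+\sum_{j\in J}\xi_j\Big\ra\le\sum_{j\in J}c_j-\ep',\qquad|\xi'|\ll\ep'\ll1.$$
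It removes from $P$ a thin neighborhood of the segment. We choose $\xi'$ so that the new normal vector lies in no rational hyperplane. Now any $2n-1$ facets with a common point include a new one. This gives 4). $\blacksquare$

\subsection{Cohomology of polyhedral sets}

\begin{thm}\label{vanishing}
a) Let $Y$ be admissible and $0<\lambda<\lambda'\le2\lambda$. For any mirror modulo $\lambda$ over $Y$ we have $H^i(Y,I_\lambda/I_{\lambda'})=0$ for $i\le2$.

b) Let $Y$ be admissible. For any mirror defined near $Y$ we have, as $L\to\infty$,
$$\dim H^0(Y,I_{-L}/I_1)=O(L^{2n}),\qquad\dim H^1(Y,I_{-L}/I_1)=O(L^{2n-2}).$$

c) Let $Y\subset Y'$ be $(2n-2)$-polyhedral sets with the same $P$. For any mirror defined near $Y'$ and any $\lambda<\lambda'$, the restriction map $H^0(Y',I_\lambda/I_{\lambda'})\to H^0(Y,I_\lambda/I_{\lambda'})$ is bijective.
\end{thm}

{\it Proof.} {\bf Step 1: reduction to one ball.} Let $\widetilde H=H+const$ be positive on $B$. Then $I_\lambda/I_{\lambda'}$ is the inductive limit of the sheaves $I_{\lambda+\delta\widetilde H}/I_{\lambda'+\delta\widetilde H}$ as $\delta\to+0$. Cohomology of a compact set commutes with inductive limits. So it suffices to prove the statements for these sheaves with small $\delta$, with constants independent of $\delta$.

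Cover $Y$ by finitely many balls $N_a$ centered in $Y$. Take them so small that the mirror is trivial over $Y\cap N_a$, and only the facets and obstacles through the center matter in $N_a$. Choose tame functions $\chi_a\ge0$ with compact support in $N_a$ such that $\sum\chi_a=1$ near $Y$. Near $D$ one starts from the product of a bump function of the invariant coordinates and a bump function of $\Im\zeta$ which is constant near $0$.

Fix a small $\ep>0$. Starting from $\lambda+\delta\widetilde H$, add the functions $\delta\ep\chi_a$ one after another. After a full round we have added the constant $\delta\ep$ on $Y$, and we start again from $\lambda+\delta\ep+\delta\widetilde H$. In the last round we decrease $\ep$ so as to arrive at $\lambda'$.

Thus our sheaf has a finite filtration with quotients $I_\tau/I_{\tau'}$, where $\tau'-\tau\ge0$ has compact support in one ball $N$. By Lemma \ref{convex}, $\tau$ and $\tau'$ are convex in the charts of $N$, with Lipschitz constant $O(\delta)$. We have $H^*(Y,I_\tau/I_{\tau'})=H^*_c(Y\cap N,I_\tau/I_{\tau'})$.

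{\bf Step 2: computation in one ball.} The set $N-Y$ is a union of open convex sets $W_j$. They are the obstacles and the half-spaces $\{\la y,\xi_j\ra>c_j\}$. Put $W_J=\bigcap_{j\in J}W_j$ and $W_\emptyset=N$. The sheaf $\Q_{Y\cap N}$ has a resolution by the sheaves $\Q_{W_J}$, placed in degrees $-|J|$. We tensor it with the summands from Lemma \ref{pieces}.

The sheaves (\ref{half}) contribute nothing. Indeed, $W_J$ is defined in $N$ by invariant functions. The slope of $v_\gamma$ along the lines is a non-zero integer, so for small $\delta$ both $v_\gamma-\tau$ and $v_\gamma-\tau'$ increase in the direction of $S$. They coincide near the ends of each line in $N$. Hence $W_J\cap S\cap\{\tau<v_\gamma\le\tau'\}$ meets each line in a half-open interval or in the empty set.

The remaining summands are $\Q_{E-E'}$, where $E=\{v_\gamma>\tau\}$ and $E'=\{v_\gamma>\tau'\}$. These are open sets, convex in the chart in which $v_\gamma$ is linear. A non-empty open convex set has $H_c^*=\Q$ in degree $2n$, and an inclusion of two such sets induces an isomorphism. Therefore $H^*_c(W_J\cap(E-E'))=0$ unless
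\begin{equation}\label{event}
W_J\cap E\ne\emptyset,\qquad W_J\cap E'=\emptyset.
\end{equation}
We conclude that {\it $\dim H^i(Y,I_\tau/I_{\tau'})$ is at most the number of pairs $(\gamma,J)$ which satisfy (\ref{event}) and $|J|=2n-i$.}

{\bf Step 3: the possible pairs.} If $J$ contains an obstacle and $Y$ is $m$-polyhedral, then $i\ge2n-m$. For admissible $Y$ this means $i\ge3$.

Suppose that $J$ consists of facets and (\ref{event}) holds. Then $W_J\cap E$ lies in the support of $\tau'-\tau$. So the concave function $v_\gamma-\tau$ attains a positive maximum on $\overline W_J\cap N$ at some point $b$. By the Lagrange multiplier rule there are $\mu_j\ge0$, vanishing unless $\la y(b),\xi_j\ra=c_j$, such that
\begin{equation}\label{lagrange}
\gamma=\sum_{j\in J}\mu_j\xi_j+O(\delta),\qquad\lambda<v_\gamma(b)=-\sum_{j\in J}\mu_jc_j+O(\delta).
\end{equation}
Since $c_j>0$, this is impossible for $\lambda>0$ and small $\delta$. This proves a).

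For $\lambda=-L$, formula (\ref{lagrange}) gives $\sum\mu_j=O(L)$ and $|\gamma|=O(L)$. If $\delta$ is small enough in terms of $L$, it forces $\gamma$ to lie in the span of the $\xi_j$. By condition 4) there are $O(L^{2n-2})$ such $\gamma$ when $|J|=2n-1$. For a given ball, a pair $(\gamma,J)$ satisfies (\ref{event}) in only a bounded number of rounds. Indeed, each full round lowers $\sup_{W_J}(v_\gamma-\tau)$ by $\delta\ep$, and (\ref{event}) requires this supremum to be positive and $O(\delta\ep)$. This proves b).

For c), use balls covering $Y'$ which are small for both sets. Call $\mathcal F$ the quotient $I_\tau/I_{\tau'}$ of one step. If the center of its ball lies in the closure of no obstacle of $Y$, then $Y=Y'$ in the ball. Otherwise there are at most $2n-3$ facets through the center. Then $|J|\le2n-2$ for both sets, so $H^0$ and $H^1$ of $\mathcal F$ vanish on both. In either case $H^i_c(Y'-Y,\mathcal F)=0$ for $i\le1$. This passes to extensions and to the inductive limit, which proves c). $\blacksquare$

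\subsection{Construction of the wall-crossing structure}

\begin{prp}\label{exist}
There is a mirror over $B'\times S^1$. Its restrictions to the circles $\{b\}\times S^1$, $b\in B^0$, form a standard wall-crossing structure.
\end{prp}

{\it Proof.} Fix $\theta$ and an admissible set $Y$. By Section \ref{mirrors} and Theorem \ref{vanishing} a) there is a compatible system of mirrors modulo $2^j\ep$ over $Y$. By Corollary \ref{local} a) they can be trivialized compatibly on small closed balls in $\Int Y$. By Corollary \ref{local} b) the transition maps converge. So there is a mirror over $\Int Y$. In the same way, two mirrors defined near $Y$ are isomorphic over $\Int Y$, and an automorphism defined near $Y$ is the identity on $Y$.

By Proposition \ref{sets} and compactness of the circle, we can exhaust $B'$ by compact sets $M_i$ with the following property. For all $i$ and $\theta$ there is an admissible $Y$ with $M_i\subset\Int Y$ and $Y\subset M_{i+1}$.

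Mirrors and isomorphisms defined near a compact subset of $B'\times\{\theta\}$ extend to nearby values of $\theta$. Hence mirrors exist near $M_{i+2}\times I$ for short arcs $I$. Two of them are isomorphic near $M_{i+1}$, locally in $\theta$, and any two such isomorphisms agree over $M_i$. So they glue to a mirror over $\Int M_i\times S^1$. The same argument glues these mirrors for all $i$.

By Section \ref{circle} we obtain a continuous family of stability data on $B^0$. Let $p\in D-\Sigma$. Near the compact set $\{p\}\times S^1$ our mirror is isomorphic to the nodal model modulo some $\ep$. By Lemma \ref{truncation} the family is standard. $\blacksquare$

Together with Proposition \ref{unique} this proves the first assertion of Theorem \ref{main}. From now on $\OO$ denotes this mirror.

\section{Functions on the mirror and algebraicity}\label{functions}

\subsection{Local coordinates}

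For fixed $\theta$ and a polyhedral set $Y$ consider the algebra
$$\widehat\OO(Y)=\bigcup_L\ \varprojlim_\lambda H^0(Y,I_{-L}/I_\lambda).$$
Sections of $\OO$ near $Y$ define elements of it, and its elements define sections of $\OO$ over $\Int Y$.

\begin{lmm}\label{siegel}
If $Y$ is admissible, then any $2n+1$ elements of $\widehat\OO(Y)$ are algebraically dependent.
\end{lmm}

{\it Proof.} By Theorem \ref{vanishing} a), the $L$-th term of the union is $H^0(Y,I_{-L}/I_1)$. By b), the monomials of degree at most $d$ in our elements span a space of dimension $O(d^{2n})$. Their number grows like $d^{2n+1}$. $\blacksquare$

Let $\partial_1,\dots,\partial_{2n}$ be a basis of invariant vector fields on the torus. We say that germs $f_1,\dots,f_{2n}$ of $\OO$ at a point of $B^0\times S^1$ are {\it coordinates} if $\det(\partial_if_j)$ is invertible in the stalk. This does not depend on the frame, since $\GG$ preserves the volume form. Coordinates are algebraically independent.

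\begin{prp}\label{peak}
Let $b\in B^0$ and $H(b)>c_*$. Assume that the lattice $\{\gamma\,|\,y_\gamma(b)=0\}$ has rank at most one. Let $\ep>0$ be small enough, and let $Y\subset\{H<H(b)+\ep\}$ be an admissible set with $b\in\Int Y$. Then $\widehat\OO(Y)$ contains coordinates at $b$.
\end{prp}

{\it Proof.} Choose a frame near the closed ball $N=\{h_b\le4\ep\}$. We have
$$\la x(b),y\ra=h_b-H-H_{\theta+\pi/2}(b).$$
This function equals $-K(b)$ at $b$, and it exceeds $-K(b)+2\ep$ on the shell $Y\cap N\cap\{h_b\ge3\ep\}$. So $x(b)$ has a small open neighborhood $O\subset\Gamma_\R$ with the following property. Put $\lambda=-L(K(b)-\ep)$, where $L>0$. Then for $\gamma\in L\cdot O$ we have $y_\gamma(b)<\lambda$, while $y_\gamma>\lambda$ on the shell.

Let $F_L$ be the span of the $e_\gamma$ with $\gamma\in\Gamma\cap L\cdot O$. Its dimension grows like $L^{2n}$. Every element of $F_L$, extended by zero outside $N$, is a section of $I_{-CL}/I_\lambda$ over $Y$. The obstruction to lifting it to $\widehat\OO(Y)$ lies in $H^1(Y,I_\lambda/I_1)$. By Theorem \ref{vanishing} b), the elements which lift form a subspace $F'_L$ of codimension $O(L^{2n-2})$.

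Filter both spaces by the valuation at $b$. Their graded pieces differ for only $O(L^{2n-2})$ values of the valuation. By our assumption on $b$, each value is taken by $O(L)$ monomials of $F_L$. Hence for all but $O(L^{2n-1})$ of the exponents $\gamma$, there is an element of $\widehat\OO(Y)$ whose germ at $b$ lies in $e_\gamma(1+I_0)$. For large $L$ these exponents include $2n$ linearly independent ones. The corresponding elements are coordinates. $\blacksquare$

\subsection{Continuation around the circle}

The functions obtained so far are defined for a single value of $\theta$. Rational curves in the mirror correspond to arcs of length $\pi$, so we have to continue the functions in $\theta$.

\begin{prp}\label{algebra}
Let $b\in B^0$ and $H_\theta(b)>c_*$ for all $\theta$. There are a neighborhood $U$ of $b$ and an algebra $\RR$ of sections of $\OO$ over $U\times[0,4\pi]$, of transcendence degree $2n$, with the following property. At every point of $U\times[0,4\pi]$ where the lattice $\{\gamma\,|\,y_\gamma=0\}$ has rank at most one, there are coordinates which are algebraic over $\RR$.
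\end{prp}

{\it Proof.} {\bf Step 1: a shrinking family of polyhedra.} Let $U$ be a small connected neighborhood of $b$. Put $c(\theta)=c_0e^{-C_0\theta}$, $\theta\in[0,4\pi]$, where first $C_0$ and then $c_0$ are chosen large. Take one fine net for a neighborhood of all the sets $\{H_\theta\le c(\theta)\}$. Define $P_\theta$ by (\ref{polytope}) with $c=c(\theta)$. Its facets are given by the functions
$$\la y,x(p_j)\ra-H_{\theta+\pi/2}(p_j)+w_j-c(\theta).$$

Near its zero set on $P_\theta$, such a function strictly increases with $\theta$, both when the point of $B$ is fixed and when $y$ is fixed. Indeed, the derivative of the first term is a combination of $\la y,y(p_j)\ra$ and $\la x,x(p_j)\ra$, which are small on $N_j$. The derivative of the second term has modulus at most $|u(p_j)|$. By (III) this is at most $Cc(\theta)$, with $C$ independent of $C_0$ and $c_0$. In particular $P_{\theta'}\subset\Int P_\theta$ for $\theta'>\theta$.

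Now repeat Steps 1 and 2 of the proof of Proposition \ref{sets}, applying Sard's theorem to $\Sigma\times\R$. This set has dimension at most $2n-3$, so we can take $m=2n-2$. We get $(2n-2)$-polyhedral sets $Y_\theta\subset P_\theta$ which contain $U$ and form a compact subset of $B'\times[0,4\pi]$.

Without changing $P_\theta$, we can also choose obstacles in an arbitrarily small neighborhood of $\Sigma$. By Theorem \ref{vanishing} c), every element of $\widehat\OO(Y_\theta)$ therefore extends to a section of $\OO$ over $B'\cap\Int P_\theta$.

{\bf Step 2: continuation.} Fix $\theta_0$. We claim that for $\theta<\theta'$ close to $\theta_0$, every section $f$ over $B'\cap\Int P_\theta$ continues along $[\theta,\theta']$ to a section near $Y_{\theta'}$.

Let $q\in Y_{\theta_0}$, and trivialize the mirror near $(q,\theta_0)$. Let $N$ be a ball centered at $q$, of a fixed small size, taken for the value $\theta$. By Corollary \ref{local} b), $f$ is given on $N\cap\Int P_\theta$ by a convergent series $\sum c_\gamma\vartheta_\gamma$. Convergence of such a series depends only on the position of the point in the charts. Let $N'$ be a much smaller neighborhood of $q$, and let $\theta''\in(\theta,\theta']$. By Step 1, the image of $N'\cap P_{\theta''}$ in each chart for $\theta''$ lies in the image of $N\cap\Int P_\theta$ in the same chart for $\theta$. So the same series converges along $(N'\cap P_{\theta'})\times[\theta,\theta']$.

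Continuation along a segment is unique, so these local continuations agree. Finitely many sets $N'$ cover $Y_{\theta'}$ for all $\theta'$ near $\theta_0$. This proves the claim.

By Step 1 the continued section extends to $B'\cap\Int P_{\theta'}$. By compactness of the interval, finitely many such steps continue any element of $\widehat\OO(Y_0)$ to a section over $U\times[0,4\pi]$. For each $\theta$ this section extends to $B'\cap\Int P_\theta$.

{\bf Step 3: the algebra.} Take $\theta=0$. Join $b$ by a path in $B^0$ to a point where $H>c_0$, and stop the path at a point where $H$ is maximal. There $dH\ne0$, because $K>0$. So we can prolong the path slightly, increasing $H$, to a point $b_1$ at which $y_\gamma\ne0$ for all $\gamma\ne0$.

By Propositions \ref{sets} and \ref{peak} there are coordinates at $b_1$ which are defined near the path and near $Y_0$. They stay algebraically independent along the path. Let $\RR$ be generated by their continuations to $U\times[0,4\pi]$.

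Let $(b',\theta)$ be a point as in the statement. Choose an admissible set $Y$ for it as in Proposition \ref{peak}. Since $c_0$ is large, $Y\subset B'\cap\Int P_\theta$. Thus $\widehat\OO(Y)$ contains both $\RR$ and coordinates at $b'$. By Lemma \ref{siegel} the latter are algebraic over $\RR$. $\blacksquare$

\subsection{Algebraicity}

Let $b$ and $\RR$ be as in Proposition \ref{algebra}. Let $\sigma$ be stability data close to $\sigma_b$, with central charge $Z^\sigma$. There is a loop $b(\theta)$ near $b$ such that $\Re(e^{-i\theta}Z(b(\theta)))=\Re(e^{-i\theta}Z^\sigma)$. By Section \ref{circle}, the torsor of $\sigma$ is the restriction of the mirror to the curve $(b(\theta),\theta)$. So we can expand the elements of $\RR$ in the canonical frames of $\sigma$.

\begin{prp}\label{rigidity}
Let $\theta\in[\pi/2,7\pi/2]$, and let the ray $l=\R_{>0}e^{i\theta}$ be rational for $\sigma$. Then the expansions of the elements of $\RR$ in the frames $s^-=s(\theta)$ and $s^+=A_ls(\theta)$ are algebraic functions.
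\end{prp}

{\it Proof.} We shift the angles so that $\theta=0$, and write $Z^\sigma=y+ix$. Here $x\neq0$, because $K(b)>0$. By rationality $\Gamma=\Lambda\oplus\Z\eta$, where $\Lambda=\{\gamma\,|\,x_\gamma=0\}$ and $x_\eta>0$. Put $t=e_\eta$.

The frames $s^\pm$ are obtained from a fixed frame by factorizing the automorphism of a narrow sector around $l$ according to the sign of $x_\gamma$. So they do not change when we move $y$ slightly and keep $x$. We may therefore assume that $\gamma\mapsto y_\gamma$ is injective.

Let $\kk$ be the set of series $\sum_{\gamma\in\Lambda}c_\gamma e_\gamma$ with $y_\gamma\to+\infty$ on the support. It is a complete non-archimedean field. It contains the field $\kk_0$ of rational functions in the $e_\gamma$, $\gamma\in\Lambda$.

{\bf Step 1: the expansions are Laurent polynomials in $t$.} Let $f\in\RR$. Its expansion in the frame $s(-\pi/4)$ converges at $\theta=-\pi/2$. So $x_\gamma\to-\infty$ on its support. Thus its degree in $t$ is bounded above, and its top term is a Laurent polynomial.

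We have $s^-=A_{[-\pi/4,0)}s(-\pi/4)$, and the logarithm of this automorphism involves only negative powers of $t$. So the expansion $f^-$ in the frame $s^-$ has the same top term. Similarly, the degree in $t$ of the expansion $f^+$ in the frame $s^+$ is bounded below, and its bottom term is a Laurent polynomial. But $f^+=A_l(f^-)$, and $A_l$ preserves the degree in $t$. Hence $f^\pm\in\kk[t^{\pm1}]$.

We embed $\RR$ in $\kk[t^{\pm1}]$ by $f\mapsto f^-$. Geometrically this is a rational curve in the mirror, defined over $\kk$. We will show that it is rigid over $\kk_0$.

{\bf Step 2: the ends of the curve.} The algebra $\RR$ lies in $\kk_1[t^{\pm1}]$ for a finitely generated field $\kk_1$. The valuations of $\kk_1(t)$ at $t=\infty$ and at $t=0$ give equality in Abhyankar's inequality, and this property passes to subfields. Hence $\RR$ contains $2n$ elements with algebraically independent top terms, and $2n$ elements with algebraically independent bottom terms.

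The top terms are Laurent polynomials, so their Jacobian is non-zero. The bottom terms are images of Laurent polynomials under the volume-preserving automorphism $A_l^{-1}$. So their Jacobian is non-zero too.

Let $\partial$ be any derivation of $\kk$ over $\kk_0$, not necessarily continuous. Extend it by $\partial t=0$. By the above, a transcendence basis of $\RR$ has non-zero Jacobian. Hence there are unique $\alpha_i\in\kk(t)$ such that the derivation
$$\nabla=\partial-\sum_{i=1}^{2n}\alpha_i\partial_i$$
annihilates $\RR$.

Consider the equations $\sum_i\alpha_i\,\partial_i\log f_j=\partial\log f_j$. For the elements with independent bottom terms, all the coefficients are regular at $t=0$ and the matrix is invertible there. So the $\alpha_i$ are regular at $t=0$. For the elements with independent top terms the same holds at $t=\infty$. There the right-hand side vanishes, since $\partial$ is zero on $\kk_0$. So $\alpha_i(\infty)=0$.

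{\bf Step 3: the other points.} Let $t_0\ne0$ belong to a finite extension $\kk'$ of $\kk$. There is a unique $\varphi\in(-\pi/2,\pi/2)$ such that the valuation of $t_0$ is $y_\eta+x_\eta\tan\varphi$. In the frame $s^-$, a germ of $\OO$ at $(b(\varphi),\varphi)$ is a Laurent series in $t$ over $\kk$ which converges for $|t|=|t_0|$. Taylor expansion at $t_0$ maps this stalk to $\kk'[[t-t_0]]$, compatibly with the $\partial_i$. The derivation $\partial$ also extends to $\kk'[[t-t_0]]$.

The function $y_\gamma\cos\varphi+x_\gamma\sin\varphi$ is injective on $\Lambda$, so its kernel has rank at most one. By Proposition \ref{algebra} there are coordinates $f_1,\dots,f_{2n}$ at $(b(\varphi),\varphi)$ which are algebraic over $\RR$. Their images in $\kk'((t-t_0))$ are algebraic over $\RR$, hence are annihilated by $\nabla$. Thus $\sum_i\alpha_i\partial_if_j=\partial f_j$, with a matrix which is invertible over $\kk'[[t-t_0]]$. So the $\alpha_i$ are regular at $t_0$.

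The rational functions $\alpha_i$ have no poles and vanish at infinity. Hence they are zero, and $\partial$ annihilates all coefficients of all $f^-$. Since $\partial$ was arbitrary and the characteristic is zero, these coefficients are algebraic over $\kk_0$. For $f^+$ one exchanges the roles of $0$ and $\infty$. $\blacksquare$

\medskip
{\it Proof of Theorem \ref{main} a).} Suppose first that $H_\theta(b)>c_*$ for all $\theta$. The automorphism $A_V$ is the transition between two frames of the form $s^\pm$, attached to the boundary rays of $V$. Let $\RR_1$ and $\RR_2=A_V(\RR_1)$ be the expansions of $\RR$ in these frames. Both consist of algebraic functions, and both have transcendence degree $2n$. So every $e_\eta$ is algebraic over $\RR_1$. Hence $A_V(e_\eta)$ is algebraic over $\RR_2$, and is an algebraic function.

For an arbitrary $b$, multiply the system by the trivial one, with base $\C$, lattice $\Z^2$ and periods $(a,ia)$, $a\in\C$. The product satisfies (I)--(III), and its potential is $H_\theta+|a|^2/2$. By Proposition \ref{unique}, its stability data at $(b,a)$ are $\sigma_b$ extended by zero. The case already treated applies at $(b,a)$ for large $a$.

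Extend $\sigma$ by zero, choosing the central charge on $\Z^2$ near $(a,ia)$ so that the boundary rays of $V$ remain rational. This is possible, because two distinct boundary rays give independent real coordinates $\Im(e^{-i\theta}\bullet)$ on $\C$. The series $A_V(e_\eta)$ do not change, so they are algebraic. $\blacksquare$

\subsection{Exponential bounds}

Let $\CC\subset\Gamma_\R$ be a closed strict convex cone, and let $G_\CC$ be the corresponding pronilpotent group for $Vect_\Gamma$. Its elements have the form $e_\eta\mapsto e_\eta\exp f(\eta)$, where $f=\sum_{\gamma\in\CC-\{0\}}f_\gamma e_\gamma$ and the $f_\gamma$ are linear forms on $\Gamma$. Call a subset of $G_\CC$ {\it bounded} if $|f_\gamma|\le R^{|\gamma|}$ for all its elements, with one constant $R$.

\begin{lmm}\label{factor}
Products and inverses of bounded sets are bounded. Consider all decompositions $\CC-\{0\}=\CC_1\sqcup\CC_2$ into two convex cones, and the corresponding factorizations $A=A_1A_2$, where $A$ runs through a bounded set. Then all the factors form a bounded set.
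\end{lmm}

{\it Proof.} If $w$ and $f$ represent $A'$ and $A$, then $A'A$ is represented by
$$w+\Phi(w),\qquad\Phi(w)=\sum_\gamma f_\gamma e_\gamma\exp w(\gamma).$$
Choose a linear function $\nu$ with $\nu(\gamma)\ge|\gamma|$ on $\CC$. Use the submultiplicative norm $\|f\|=\sum|f_\gamma|e^{-r\nu(\gamma)}$. For large $r$ we have $\sum|f_\gamma|(1+|\gamma|)e^{|\gamma|-r\nu(\gamma)}\le1/2$ for all $A$ in a given bounded set. Then $\Phi$ has norm and Lipschitz constant at most $1/2$ on the unit ball. This proves the statement on products.

Let $\Pi$ be the projection to the monomials from $\CC_1$. It has norm at most one. So the equation $w=-\Pi\Phi(w)$ has a solution in the unit ball. The corresponding $A'$ belongs to $G_{\CC_1}$, and $A'A\in G_{\CC_2}$. Hence $A'=A_1^{-1}$, and the elements $A_1^{-1}$ and $A_2$ form bounded sets. The case $\CC_2=\emptyset$ gives the statement on inverses. $\blacksquare$

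\medskip
{\it Proof of Theorem \ref{main} b).} Choose finitely many strict sectors $V'$ with rational slopes such that every closed sector of angle $\pi/2$ lies in the interior of one of them. Let $b\in B^0$. Choose $\sigma$ very close to $\sigma_b$, with central charge taking values in $\Q+i\Q$.

By a), the series $A^\sigma_{V'}(e_\eta)/e_\eta$ are algebraic. Each of them is supported in a closed strict convex cone, so it is an ordinary power series in a suitable basis of $\Gamma$. Algebraic power series converge. Hence the elements $A^\sigma_{V'}$ are bounded.

Let $b'$ be near $b$, and let $V$ have angle at most $\pi/2$. By the wall-crossing formula, the automorphism $A_V$ of $\sigma_{b'}$ is the middle factor of one of the $A^\sigma_{V'}$. The factorization is taken with respect to the two hyperplanes which $Z(b')$ maps to the boundary lines of $V$. By Lemma \ref{factor} all these $A_V$ satisfy one exponential bound. In particular the four quadrants give an analytic representative of $\sigma_{b'}$. So $\sigma_{b'}$ is analytic in the sense of [KoSo4], Section 3.4.

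If $b'$ is generic, the charges on a ray $l$ are proportional to each other. Then $A_l$ is represented by $f_\gamma=a(\gamma)\la\gamma,\bullet\ra$. So the $a(\gamma)$ are exponentially bounded, and by M\"obius inversion so are the $\Omega(\gamma)$. $\blacksquare$

\section{Final remarks: examples and further questions}\label{final}

\subsection{Examples}

1) {\it Scale-invariant systems.} Suppose that $\C^*$ acts linearly on $B=\C^n$ with positive weights, and that $Z$ is homogeneous of positive weight. Then $Z$ lies in the image of $dZ$, so we can take $u=0$. The function $K$ is non-negative and homogeneous. Being strictly plurisubharmonic, it cannot vanish along a non-zero orbit. Hence (III) is automatic. Thus Theorem \ref{main} applies to every such superconformal Seiberg-Witten geometry which is nodal in codimension one.

2) {\it Hitchin systems.} Consider the $GL(r)$ Hitchin system, $r\ge2$, of a compact curve of genus at least $3$. It is scale-invariant, and the general singular spectral curve is irreducible with one node. At such a curve the tangent vectors to $B$ are the sections of the dualizing sheaf. The form $dZ_{\gamma_0}$ is proportional to the residue at the node, and its kernel is the space of holomorphic differentials on the normalization. Together with the Picard-Lefschetz formula this gives (II) with $k=1$. So Theorem \ref{main} holds in every rank, although the spectral curves over $\Sigma$ can be reducible or non-reduced.

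3) {\it Rank one.} For $n=1$ every active ray is rational, so all the series $A_l(e_\eta)$ are algebraic. For the original Seiberg-Witten family, with period $a$ at infinity, $K$ grows like $|a|^2\log|a|$ and $u=O(|a|^2)$. So (III) also allows asymptotically free behavior.

In all cases Theorem \ref{main} b) and the Support Property give $\sum_\gamma|\Omega_b(\gamma)|e^{-R|Z_\gamma(b)|}<\infty$ for generic $b$ and large $R$. This is the convergence condition of [Br].

\subsection{What is not proved here}

We have worked with the invariants determined by the base of the integrable system. We have not proved that they are integers, or that they coincide with the invariants of a Fukaya category, as conjectured in [KoSo3]. We have not treated semipolarized systems, for which the form on $\Gamma$ has a kernel. Theorem \ref{main} a) makes no claim about irrational rays. Finally, Proposition \ref{algebra} is weaker than the prediction of [KoSo3] that the whole mirror is an affine variety of finite type.

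\section{Appendix: proof of Proposition \ref{potentials}}

\subsection{Bounds near the discriminant}

By (II), the form $\la Z,dZ\ra$ has at most logarithmic growth near $D-\Sigma$. By the theorems of Riemann and Hartogs it extends to $B$, and so does $u$. In the same way $Z_\xi$ extends for a flat single-valued $\xi$.

By (II), $g$ dominates a smooth Hermitian metric near $D-\Sigma$. Let $f$ be holomorphic. In special coordinates on $B^0$ we have $|df|^2_g=const\cdot\overline w^{\,T}(\Im\tau)^{-1}w$. Here the period matrix $\tau$ and the vector $w$ of derivatives of $f$ are holomorphic. This expression is jointly convex in $(w,\Im\tau)$, so $|df|_g^2$ is plurisubharmonic.

A plurisubharmonic function on $B^0$ which is bounded above near $D-\Sigma$ extends to $B$ (see [GrRe]). Hence $|df|_g$ is locally bounded, and $K$ extends to a plurisubharmonic function on $B$. Taking local coordinates for $f$, we see that $g$ dominates a smooth metric near every point of $B$. So $K$ is strictly plurisubharmonic.

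The image $F$ of $dZ$ defines a polarized variation of Hodge structure of weight one. Write $Z=Z^{1,0}+Z^{0,1}$ with $Z^{1,0}\in F$. In the Hodge norm we have $K=|Z^{1,0}|^2-|Z^{0,1}|^2$, and $|Z^{0,1}|$ is proportional to $|du|_g$. Hence $K$ and the Hodge norm of $Z$ are locally bounded on $B$.

\subsection{The limit of the central charge}

For $p\in B^0$ part b) follows from (\ref{basic}). Let $p\in D$. Choose a resolution $\rho$ of a neighborhood of $p$, which is an isomorphism outside $D$, such that $\rho^{-1}(D)$ has simple normal crossings and $E=\rho^{-1}(p)$ is a divisor. Locally, after a finite cover, we are on a polydisc with coordinates $s_j$ and unipotent monodromies $\exp N_j$.

We use the following standard facts (see [Sch], [CaKaSch]). In weight one $N_iN_j=0$, and the Hermitian forms $-\la N_jv,\overline v\ra$ are non-negative. In the canonical extension, $F$ extends to a subbundle, and the Hodge metric and its inverse have logarithmic growth. The form $\frac i2\la v,\overline v\ra$ is positive definite on $F(0)\cap\bigcap_j\ker N_j$.

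Write $Z=v+\sum_j\frac{\log s_j}{2\pi i}N_jv$. Since $Z$ has bounded Hodge norm, $v$ is holomorphic on the polydisc. We have
\begin{equation}\label{Kformula}
K=\tfrac i2\la v,\overline v\ra-\frac1{2\pi}\sum_j\la N_jv,\overline v\ra\log\frac1{|s_j|}.
\end{equation}
Since $K$ is bounded, $N_jv=0$ on $\{s_j=0\}$. Hence $K\circ\rho$ extends continuously. It is plurisubharmonic, so it is constant on the fibers of $\rho$. Thus $K$ is continuous, which completes a).

Take a general point of a component $\{s_1=0\}$ of $E$. Along this component $K=\frac i2\la v,\overline v\ra$ is constant. The tangential derivatives of $v$ lie in $F\cap\ker N_1$. Taking $\partial\overline\partial$ and using the positivity, we see that they vanish. So $Z$ is locally constant along $E$.

Thus near each point of $E$ there is a unique flat section which is the limit of $Z$ at $E$, namely $v(0)$. It is single-valued. By uniqueness these sections descend from the finite covers and glue to a flat section $Z(p)$ near $p$. We have $Z_\xi(p)=\la\xi,Z(p)\ra$ and $K(p)=\la y(p),x(p)\ra$.

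\subsection{Positivity}

Put $Z'=Z-Z(p)$. Define $K'$ and $u'$ for $Z'$ as before, with $u'(p)=0$. Then $K'$ is continuous and strictly plurisubharmonic near $p$. Comparing differentials and values at $p$, we get $h_p=\frac12(K'-\Im(e^{-2i\theta}u'))$. So it suffices to show that $K'>0$ in a punctured neighborhood of $p$, and that $u'=o(K')$ at $p$.

In each of finitely many polydiscs covering $E$, principalize the ideal generated by the components of $v-Z(p)$, keeping normal crossings. Near a point $s=0$ over $p$ we then have $v-Z(p)=s^av_1(s)$, where $s^a\ne1$ is a monomial and $v_1(0)\neq0$. The quotient $K'/|s^a|^2$ is given by (\ref{Kformula}) with $v_1$ in place of $v$. Furthermore
$$du'=s^{2a}\Big(\la v_1,dv_1\ra+\sum_j\la v_1,N_jv_1\ra\frac{ds_j}{2\pi is_j}\Big).$$
It follows that $u'/s^{2a}$ is holomorphic, and that it vanishes at $0$ if all $N_jv_1(0)=0$.

If some $N_jv_1(0)\ne0$, then $K'/|s^a|^2\to+\infty$ as $s\to0$. Otherwise choose $j$ with $a_j>0$. The inclusion $s_j\,\partial Z'/\partial s_j\in F$ gives $v_1(0)\in F(0)$. So $K'/|s^a|^2$ has a positive lower bound near $0$. In both cases $K'\ge const\cdot|s^a|^2$ and $u'=o(K')$.

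Finally, $K'$ vanishes identically on the hyperplanes $\{s_j=0\}$ with $a_j>0$. Since $K'$ is strictly plurisubharmonic near $p$, these hyperplanes are mapped to the point $p$. Hence $K'>0$ away from $p$. The fiber over $p$ is compact, so these local statements give the result. $\blacksquare$

\vspace{5mm}

{\bf References}

\vspace{2mm}
[AnGr] A. Andreotti, H. Grauert, Th\'eor\`emes de finitude pour la cohomologie des espaces complexes, Bull. Soc. Math. France 90 (1962), 193-259.

\vspace{2mm}
[Br] T. Bridgeland, Riemann-Hilbert problems from Donaldson-Thomas theory, arXiv:1611.03697.

\vspace{2mm}
[BrSm] T. Bridgeland, I. Smith, Quadratic differentials as stability conditions, arXiv:1302.7030.

\vspace{2mm}
[BuLeMoMuRe] A. Burcroff, K. Lee, L. Mou, G. Musiker, M. Reineke, Cluster scattering diagrams via quiver moduli and tight gradings, arXiv:2511.14672.

\vspace{2mm}
[CaKaSch] E. Cattani, A. Kaplan, W. Schmid, Degeneration of Hodge structures, Ann. of Math. 123 (1986), 457-535.

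\vspace{2mm}
[GaLoMaMoNe] D. Galakhov, P. Longhi, T. Mainiero, G. Moore, A. Neitzke, Wild wall crossing and BPS giants, arXiv:1305.5454.

\vspace{2mm}
[Gi] J. Giraud, Cohomologie non ab\'elienne, Springer, 1971.

\vspace{2mm}
[Gr] Y. Groman, Closed-string reconstruction of SYZ mirrors, arXiv:2612.51089.

\vspace{2mm}
[GrRe] H. Grauert, R. Remmert, Plurisubharmonische Funktionen in komplexen R\"aumen, Math. Z. 65 (1956), 175-194.

\vspace{2mm}
[GroSi] M. Gross, B. Siebert, From real affine geometry to complex geometry, Ann. of Math. 174 (2011), 1301-1428.

\vspace{2mm}
[Ha] F. Haiden, 3-d Calabi-Yau categories for Teichm\"uller theory, arXiv:2104.06018.

\vspace{2mm}
[HoMo] J. Horn, M. M\"oller, Wall-crossing formulas via spectral networks, arXiv:2508.07727.

\vspace{2mm}
[KiTa] O. Kidwai, G. Tahar, Spectral networks for polynomial cubic differentials, arXiv:2507.07971.

\vspace{2mm}
[KoSo1] M. Kontsevich, Y. Soibelman, Stability structures, motivic Donaldson-Thomas invariants and cluster transformations, arXiv:0811.2435.

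\vspace{2mm}
[KoSo2] M. Kontsevich, Y. Soibelman, Affine structures and non-archimedean analytic spaces, arXiv:math/0406564.

\vspace{2mm}
[KoSo3] M. Kontsevich, Y. Soibelman, Wall-crossing structures in Donaldson-Thomas invariants, integrable systems and Mirror Symmetry, arXiv:1303.3253.

\vspace{2mm}
[KoSo4] M. Kontsevich, Y. Soibelman, Analyticity and resurgence in wall-crossing formulas, arXiv:2005.10651.

\vspace{2mm}
[Ma] T. Mainiero, Algebraicity and asymptotics: an explosion of BPS indices from algebraic generating series, arXiv:1606.02693.

\vspace{2mm}
[Re] M. Reineke, Cohomology of quiver moduli, functional equations, and integrality of Donaldson-Thomas type invariants, Compositio Math. 147 (2011), 943-964.

\vspace{2mm}
[Sch] W. Schmid, Variation of Hodge structure: the singularities of the period mapping, Invent. Math. 22 (1973), 211-319.

\end{document}
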